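# Boolean function monotonicity testing requires $\tilde\Omega(n^{1/2})$ queries: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of the theorem of Chen, Chen, Cui, Pires and Stockwell [CCCPS25] that adaptive, two-sided monotonicity testing takes $\Omega(n^{1/2-c})$ queries for every constant $c>0$. The proof rests on one pigeonhole argument and one union bound, both about a fixed set of queries. With different parameters it gives $\Omega(\sqrt n/\log^3 n)$ at an absolute constant distance, matching the upper bound of [KMS18] up to logarithmic factors.

## 1 Introduction

Property testing asks how little of a large object one must inspect to tell whether it has a given property or is far from having it. Monotonicity of Boolean functions is one of its oldest problems. A function $f:\{0,1\}^n\to\{0,1\}$ is *monotone* if $f(x)\le f(y)$ whenever $x\le y$ coordinatewise. It is *$\epsilon$-far* from monotone if at least $\epsilon 2^n$ of its values must be changed to make it monotone. An *$\epsilon$-tester* is a randomized algorithm that queries values of $f$, possibly adaptively. It must accept monotone functions and reject $\epsilon$-far functions, each with probability at least $2/3$.

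The best known tester makes $\tilde O(\sqrt n/\epsilon^2)$ queries [KMS18], and [CCCPS25] showed that the exponent $1/2$ cannot be improved. Their proof follows an adaptive algorithm query by query and keeps a detailed record of what it has learned. We show that no such record is needed.

### 1.1 Our Results

Our main contribution is a simpler proof of the main theorem of [CCCPS25].

**Theorem 1.** *For every constant $c>0$ there is a constant $\epsilon_c>0$ such that every $\epsilon_c$-tester for monotonicity, even an adaptive one with two-sided error, makes $\Omega(n^{1/2-c})$ queries.*

The proof is contained in Sections 2–4 and uses no earlier result on testing. One further calculation, which is not needed for Theorem 1, removes the constant $c$.

**Theorem 2.** *Every $(1/2000)$-tester for monotonicity, even an adaptive one with two-sided error, makes $\Omega(\sqrt n/\log^3 n)$ queries.*

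The construction behind Theorem 2 answers the question left open in [CCCPS25, Section 6], namely whether levels can be added without an exponential loss in distance. The theorem also extends their $\tilde\Omega(\sqrt n)$ bound from constantly many rounds of adaptivity to all algorithms.

### 1.2 Technical Overview

We use a distribution $\mathcal D_{\rm yes}$ over monotone functions and a distribution $\mathcal D_{\rm no}$ over functions that are often far from monotone. We first recall the constructions from which they descend.

#### 1.2.1 [BB16] and [CWX17]: One and Two Levels

Talagrand's random DNF [Tal96] has about $2^{\sqrt n}$ terms of size $\sqrt n$. A typical point satisfies exactly one term with constant probability, so the terms cut much of the cube into small cells. Belovs and Blais [BB16] used this DNF to hide violations of monotonicity. A term constrains only the $1$'s of a point. To constrain the $0$'s as well, Chen, Waingarten and Xie [CWX17] placed random clauses below each term.

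#### 1.2.2 [CCCPS25]: Multilevel Talagrand Functions

The construction of [CCCPS25] continues this alternation down a tree of constant depth. Its leaves carry random constants in $\mathcal D_{\rm yes}$. In $\mathcal D_{\rm no}$ they carry $x_s$ or $\overline{x_s}$, for one secret variable $s$ shared by all leaves. A coordinate is *dangerous* if two queries that reach a common leaf differ on it. The two distributions look the same unless $s$ is dangerous, so the task is to show that there are only $o(n)$ dangerous coordinates.

We take this framework from [CCCPS25]. We also take their observation that a node and its parent together constrain both the $0$'s and the $1$'s of a query. Lemmas 3.2 and 3.4 below adapt the corresponding easy steps of their proof.

What we replace is the bound on the number of dangerous coordinates, which is the main work of that paper. There it has three parts:

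- a stronger oracle and a description of its outcomes (their Section 3.4);
- a double-counting analysis of a term conditioned on past outcomes (their Section 4.2);
- a system of inequalities, solved by a smoothing lemma and an induction over levels (their Section 4.1).

#### 1.2.3 Proof Overview of Theorem 1

With the ordinary one-bit oracle, a deterministic $q$-query algorithm has at most $2^q$ possible query sets. It therefore suffices to bound the number of dangerous coordinates of a *fixed* query set, with failure probability much smaller than $2^{-q}$.

For a fixed set, all dangerous coordinates are witnessed by $q$ pairs of queries, each pair sharing a leaf. We give this list of pairs and leaves a single numerical *cost*, and prove two facts about it.

1. In a tree of depth $L$, the number of dangerous coordinates is at most $2q^{1/(L-1)}$ times the cost. The reason is that the number of pairs passing through a node cannot drop by more than a factor $q^{1/(L-1)}$ at every level.
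2. The probability that a random tree realizes a given list decays exponentially in its cost. By a union bound, no list of cost above $O(q\sqrt n\log n)$ is realized, except with probability $n^{-q}$.

Hence there are $O(q^{1+1/(L-1)}\sqrt n\log n)$ dangerous coordinates, and Theorem 1 follows by taking $L$ to be a large constant.

The argument allows a query to reach many leaves. We can thus drop the unique-activation rule of [CCCPS25] and use a plain Boolean formula.

#### 1.2.4 Proof Overview of Theorem 2

When $L=\Theta(\log n)$, the factor $q^{1/(L-1)}$ is a constant. The difficulty is to keep the root sensitive to leaves that are so far away.

On a fixed input, our formula computes the winner of a game on a random tree with nearly Poisson offspring. Such games are critical when the mean offspring is $e$, a threshold that goes back to Karp and Sipser [KS81]; see [HM21, MS18]. At this value, the effect of flipping all leaves decays only like $1/L$.

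Two levels at the top, shaped like the tribes function [BL85], raise $1/L$ to a constant. This use of a noise-sensitive monotone function is in the spirit of O'Donnell's hardness amplification [O'D04].

### 1.3 Previous Work

Goldreich, Goldwasser, Lehman and Ron [GGLR98] introduced the problem and the edge tester, which needs $O(n/\epsilon)$ queries. The exponent of $n$ was lowered to $7/8$ by Chakrabarty and Seshadhri [CS16], to $5/6$ by Chen, Servedio and Tan [CST14], and to $1/2$ by Khot, Minzer and Safra [KMS18]. All of these testers are nonadaptive.

For nonadaptive testers, Fischer et al. [FLN+02] proved an $\Omega(\sqrt n)$ lower bound under one-sided error. We borrow a spanning-forest step from that proof. Under two-sided error, the nonadaptive bound reached $\tilde\Omega(\sqrt n)$ through [CST14, CDST15, CWX17].

For adaptive testers, the successive bounds were $\tilde\Omega(n^{1/4})$ [BB16], $\tilde\Omega(n^{1/3})$ [CWX17] and $\Omega(n^{1/2-c})$ [CCCPS25]. The last is listed as the best known in [Nai26], and we know of no other proof of it. Enumerating the branches of a decision tree is a folklore way to remove adaptivity, normally at an exponential cost in queries. Here the factor $2^q$ multiplies only a failure probability.

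**Organization.** Section 2 fixes notation and Section 3 defines the two distributions. Theorem 1 is proved in Section 4 and Theorem 2 in Section 5. Section 6 concludes.

## 2 Preliminaries

Throughout, $n$ is sufficiently large, $[n]=\{1,\dots,n\}$, and $|x|$ is the Hamming weight of $x$. A *middle point* is an $x\in\{0,1\}^n$ with $\big||x|-n/2\big|\le\sqrt n$.

For $s\in[n]$, an *$s$-edge* is a pair $(x,y)$ of middle points that differ only at $s$, with $x_s=0$ and $y_s=1$. A function $f$ *violates* it if $f(x)=1$ and $f(y)=0$.

**Fact 2.1.** *For each $s$, the number of $s$-edges is at least $2^{n-2}$. A function that violates at least $\epsilon 2^n$ of them is $\epsilon$-far from monotone.*

*Proof.* A setting of the other $n-1$ coordinates gives an $s$-edge if its weight is within $\sqrt n-1/2$ of $(n-1)/2$. By Chebyshev's inequality, at least half of the settings do. The $s$-edges are disjoint, and each violated one forces a change at one of its ends. ∎

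For $b\in\{0,1\}$, a *random $b$-term of size $k$* is a function $T$ obtained by choosing $k$ coordinates independently and uniformly from $[n]$. We set $T(x)=1$, and say that $x$ *satisfies* $T$, if $x$ equals $b$ on all the chosen coordinates. Otherwise $T(x)=0$.

A middle point $x$ satisfies $T$ with probability between $2^{-k}(1-2/\sqrt n)^k$ and $2^{-k}(1+2/\sqrt n)^k$. Hence

$$
e^{-3k/\sqrt n}\ \le\ 2^k\Pr[T(x)=1]\ \le\ e^{3k/\sqrt n}. \tag{1}
$$

## 3 Multilevel Talagrand Formulas

### 3.1 Trees and Formulas

The parameters are positive integers: a depth $L$, a term size $k$, and arities $N_1,\dots,N_L$. Theorem 1 uses only the *standard parameters*

$$
L\ge2\ \text{ a constant},\qquad k=\lfloor\sqrt n\rfloor,\qquad N_1=\dots=N_L=2^k .
$$

So that Section 5 can reuse the proof, we allow any parameters satisfying

$$
2\le L\le\ln n,\qquad k\le\sqrt n,\qquad N_{j+1}\cdots N_L\le n\,2^{k(L-j)}\quad\text{for }0\le j\le L. \tag{2}
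$$

Take the tree with its root at level $0$ and its leaves at level $L$, in which each node at level $j-1$ has $N_j$ children. Give each node $u$ at level $j\ge1$ an independent random $(j\bmod 2)$-term $T_u$ of size $k$. Write $M$ for the collection of all these terms. A point *reaches* a leaf $w$ if it satisfies every term on the path from the root to $w$, including $T_w$.

Given a Boolean function $g_w$ at each leaf $w$, define at each internal node $v$

$$
g_v(x)=\bigvee_{u\text{ child of }v}\big(T_u(x)\wedge\neg g_u(x)\big). \tag{3}
$$

The resulting function $f$ equals $g_{\rm root}$ on middle points, $0$ on points of smaller weight, and $1$ on points of larger weight.

### 3.2 Distributions $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$

Draw independently the terms $M$, a uniform bit $b_w$ for each leaf $w$, and a uniform secret variable $s\in[n]$.

- In $\mathcal D_{\rm yes}$, the leaf functions are $g_w(x)=b_w$.
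- In $\mathcal D_{\rm no}$, the leaf functions are $g_w(x)=b_w\oplus x_s$.

We write $\mathcal D_{\rm no}^s$ for $\mathcal D_{\rm no}$ with the secret variable fixed to $s$.

**Lemma 3.1.** *A function $f\sim\mathcal D_{\rm yes}$ is always monotone.*

*Proof.* Terms are nondecreasing at odd levels and nonincreasing at even levels, and the leaf functions are constant. By (3) and induction from the leaves, $g_v$ is nondecreasing at even levels and nonincreasing at odd levels. So $g_{\rm root}$ is monotone, and the truncation preserves this. ∎

**Lemma 3.2.** *Under the standard parameters, each $s$-edge is violated by $f\sim\mathcal D_{\rm no}^s$ with probability at least $e^{-24L}/2$.*

*Proof.* Let $(x,y)$ be an $s$-edge and let $N=2^k$. For a random term $T$, one of the events $T(x)=1$ and $T(y)=1$ contains the other. By (1), both have probability between $e^{-3}/N$ and $e^3/N$.

Consider the event, at a given internal node $v$, that the term of one child $u$ is satisfied by both points and the terms of the other children by neither. Its probability is at least

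$$
N\cdot\frac{e^{-3}}N\Big(1-\frac{e^3}N\Big)^{N-1}\ge e^{-24}.
$$

When it occurs, $g_v=\neg g_u$ at both $x$ and $y$. The terms below $u$ are independent of this event, so we can repeat the argument at $u$.

Starting at the root, with probability at least $e^{-24L}$ we arrive at a leaf $w$ such that $f=g_w\oplus(L\bmod2)$ at both points. One of the two values of $b_w$ then violates the edge. ∎

### 3.3 Dangerous Sets

**Definition 3.3.** Fix $M$ and a set $Q$ of middle points. The *dangerous set* $D(Q)$ consists of all $i\in[n]$ such that $x_i\ne y_i$ for some $x,y\in Q$ that reach a common leaf.

**Lemma 3.4.** *Fix $M$, $Q$ and $s\notin D(Q)$. Over the choice of the bits $b_w$, the vector $(f(x))_{x\in Q}$ has the same distribution under $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}^s$.*

*Proof.* By (3), $f(x)$ is determined by $M$ and the values $g_w(x)$ at the leaves that $x$ reaches. All points of $Q$ that reach $w$ have the same $s$-th bit. Call it $c_w$, and put $c_w=0$ if there are no such points.

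On $Q$, the no-function with bits $(b_w)$ then agrees with the yes-function with bits $(b_w\oplus c_w)$. The latter bits are again uniform and independent. ∎

## 4 Lower Bounds for Adaptive Monotonicity Testing

Both main theorems come from the following statement.

**Theorem 4.1.** *Let $\gamma>0$ be a constant and let the parameters satisfy (2). Suppose that for every $s$, each $s$-edge is violated by $f\sim\mathcal D_{\rm no}^s$ with probability at least $\gamma$. Then every $(\gamma/8)$-tester makes*

$$
\Omega\big((k/\ln n)^{1-1/L}\big)
$$

*queries, where the hidden constant depends only on $\gamma$.*

*Proof of Theorem 1 assuming Theorem 4.1.* Use the standard parameters with $1/(2L)<c$. Lemma 3.2 supplies $\gamma=e^{-24L}/2$. The bound is $\Omega(n^{1/2-1/(2L)}/\ln n)$, which is $\Omega(n^{1/2-c})$. ∎

Theorem 4.1 rests on two lemmas about the following notion. In the definition and in both lemmas, $q$ is an integer with $1\le q\le\sqrt n$, and $Q$ is a fixed set of at most $q$ middle points.

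**Definition 4.2.** A *configuration* $C$ over $Q$ is a sequence of $q$ triples $(x^t,y^t,w^t)$, repetitions allowed, where $x^t,y^t\in Q$ and $w^t$ is a leaf. We say that $M$ *realizes* $C$ if $x^t$ and $y^t$ reach $w^t$ for every $t$.

A triple *passes through* the nodes on the path from the root to its leaf. Let $U(C)$ be the set of non-root nodes through which some triple passes. For $u\in U(C)$ at level $j$, let $P_u$ be the set of points in the triples that pass through $u$. Define

$$
A_u=\{i\in[n]: x_i=j\bmod 2\ \text{ for all }x\in P_u\},\qquad d_u=\frac n2+\sqrt n-|A_u| .
$$

Since $P_u$ contains a middle point, $d_u\ge0$. Finally, let $\operatorname{cost}(C)=\sum_{u\in U(C)}d_u$. The cost does not depend on $M$.

**Lemma 4.3.** *Every $M$ for which $D(Q)\neq\emptyset$ realizes a configuration $C$ over $Q$ with*
$$|D(Q)|\le 2q^{1/(L-1)}\operatorname{cost}(C).$$

**Lemma 4.4.** *The probability that $M$ realizes some configuration over $Q$ of cost greater than $3qn\ln n/k$ is at most $n^{-q}$.*

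*Proof of Theorem 4.1 assuming Lemmas 4.3 and 4.4.* Let $\epsilon=\gamma/8$. By Fact 2.1, the distance of $f\sim\mathcal D_{\rm no}$ from monotone has expectation at least $2\epsilon$. The distance is at most $1$, so $f$ is $\epsilon$-far with probability at least $\epsilon$.

Given an $\epsilon$-tester, reduce its error to $\epsilon/4$ by taking the majority of $O(\log(1/\epsilon))$ runs. Let $q$ be the resulting number of queries. We may assume $q\le\sqrt n$, since otherwise the bound holds.

The amplified tester accepts $\mathcal D_{\rm yes}$ with probability at least $1-\epsilon/4$, by Lemma 3.1. It rejects $\mathcal D_{\rm no}$ with probability at least $3\epsilon/4$. Fixing its coins gives a decision tree $\mathsf{ALG}$ of depth at most $q$ with

$$
\Pr_{\mathcal D_{\rm yes}}[\mathsf{ALG}\text{ accepts}]-\Pr_{\mathcal D_{\rm no}}[\mathsf{ALG}\text{ accepts}]\ \ge\ \epsilon/2. \tag{4}
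$$

The tree $\mathsf{ALG}$ has at most $2^q$ branches. For a branch $\pi$, let $Q_\pi$ be the set of middle points queried along it. These sets do not depend on $M$. Put

$$
\beta=\frac{6\,q^{L/(L-1)}\ln n}{k},
$$

and call $M$ *good* if $|D(Q_\pi)|\le\beta n$ for every branch $\pi$. By the two lemmas and a union bound over branches, $M$ is good except with probability $2^qn^{-q}\le2/n$.

Fix a good $M$ and a branch $\pi$. Whether $f$ follows $\pi$ depends only on its values on $Q_\pi$, because its values at non-middle points are fixed. The secret variable lies outside $D(Q_\pi)$ with probability at least $1-\beta$. So Lemma 3.4 gives

$$
\Pr_{\mathcal D_{\rm no}}[f\text{ follows }\pi\mid M]\ \ge\ (1-\beta)\Pr_{\mathcal D_{\rm yes}}[f\text{ follows }\pi\mid M].
$$

Summing over accepting branches and averaging over $M$ shows that the left side of (4) is at most $\beta+2/n$. Hence $\beta\ge\epsilon/4$, that is, $q\ge\big(\epsilon k/(24\ln n)\big)^{1-1/L}$. ∎

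### 4.1 Proof of Lemma 4.3

Join two distinct points of $Q$ if they reach a common leaf, and take a spanning forest of this graph. The forest has at least one edge and fewer than $q$ edges. Turn each forest edge into a triple by adding a leaf that both ends reach, and repeat triples until there are $q$. This gives a configuration $C$ that $M$ realizes.

If two joined points differ at $i$, then so do the ends of some edge on the forest path between them. Thus every $i\in D(Q)$ has $x^t_i\ne y^t_i$ for some $t$.

Let $\rho=q^{1/(L-1)}$, and let $m_u$ be the number of triples passing through $u$, counted with repetition. Call a node $u\in U(C)$ *heavy* if its level is at least $2$ and $m_u\ge m_{\operatorname{par}(u)}/\rho$, where $\operatorname{par}(u)$ is its parent. We make three observations.

1. *Every triple passes through a heavy node.* Otherwise its leaf $w$ would have $m_w<q/\rho^{L-1}=1$.
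2. *Every node $v$ has at most $\rho$ heavy children.* Indeed, the numbers $m_u$ of its children sum to $m_v$.
3. *If $u$ is heavy with parent $v$, the points of $P_u$ agree on all but at most $d_u+d_v$ coordinates.* Since $P_u\subseteq P_v$, these points all take one value on $A_u$ and the opposite value on $A_v$. The two sets are therefore disjoint, and they leave $n-|A_u|-|A_v|\le d_u+d_v$ coordinates.

By the first observation, each $i\in D(Q)$ is a coordinate on which the points of $P_u$ disagree, for some heavy $u$. The other two observations then give

$$
|D(Q)|\ \le\sum_{u\text{ heavy}}\big(d_u+d_{\operatorname{par}(u)}\big)\ \le\ (1+\rho)\operatorname{cost}(C)\ \le\ 2\rho\operatorname{cost}(C).\qquad∎
$$

### 4.2 Proof of Lemma 4.4

A configuration $C$ is realized exactly when, for every $u\in U(C)$, all $k$ coordinates of $T_u$ lie in $A_u$. For one node this has probability

$$
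\Big(\frac{|A_u|}n\Big)^k=2^{-k}\Big(1+\frac2{\sqrt n}-\frac{2d_u}n\Big)^k\le 2^{-k}\,e^{2-2kd_u/n},
$$

where we used $k\le\sqrt n$. The terms are independent, and $|U(C)|\le qL\le q\ln n$. So if $\operatorname{cost}(C)>3qn\ln n/k$, then

$$
\Pr[M\text{ realizes }C]\ \le\ 2^{-k|U(C)|}\cdot n^{2q}\cdot n^{-6q}. \tag{5}
$$

It remains to sum the weights $2^{-k|U(C)|}$ over all configurations. Choose the triples one at a time. Call a node *old* if it is the root or an earlier triple passes through it. The next triple is specified by:

- its two points, in at most $q^2$ ways;
- the last old node on its path, in at most $qL$ ways;
- a leaf below that node, in at most $n2^{k(L-j)}$ ways by (2), where $j$ is the level of the node.

This triple adds $L-j$ nodes to $U(C)$, so it multiplies the weight by $2^{-k(L-j)}$. Each step therefore multiplies the total weight by at most $q^3Ln\le n^3$, and

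$$
\sum_C 2^{-k|U(C)|}\le n^{3q}.
$$

By (5) and a union bound, the probability in the lemma is at most $n^{3q+2q-6q}=n^{-q}$. ∎

This completes the proof of Theorem 1.

## 5 Tight Lower Bounds up to Logarithmic Factors

We now apply Theorem 4.1 to a tree of logarithmic depth. Set

$$
L=\Big\lfloor\frac{\ln n}3\Big\rfloor,\qquad k=\Big\lfloor\frac{\sqrt n}{16L^2}\Big\rfloor,\qquad N_j=\big\lceil\mu_j\,e^{\mu_{j+1}}\,2^k\big\rceil,
$$

where $\mu_2=L$, $\mu_{L+1}=\ln2$, and $\mu_j=1$ for every other $j\in[L]$. Each ratio $N_j/2^k$ is at least $1$. The product of these ratios is at most $3^L\cdot3L\cdot3^{L-2}\le L\,9^L\le n$. Hence (2) holds.

**Lemma 5.1.** *With these parameters, each $s$-edge is violated by $f\sim\mathcal D_{\rm no}^s$ with probability at least $1/240$.*

*Proof of Theorem 2 assuming Lemma 5.1.* Apply Theorem 4.1 with $\gamma=1/240$, noting that $\gamma/8>1/2000$. Since $n^{1/L}=O(1)$, the bound is $\Omega(k/\ln n)=\Omega(\sqrt n/\log^3n)$. ∎

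### 5.1 Proof of Lemma 5.1

Fix an $s$-edge $(x,y)$. All probabilities are over $\mathcal D_{\rm no}^s$.

A non-root node $u$ *fires* on a point $z$ if $T_u(z)=1$ and $g_u(z)=0$. By (3), $g_v(z)=0$ exactly when no child of $v$ fires on $z$. The pairs $(T_u,g_u)$ of the children of $v$ are independent and identically distributed, and $T_u$ is independent of $g_u$.

For a node $u$ at level $j$, define

$$
p_j(z)=\Pr[g_u(z)=0],\qquad\text{and for }j\ge1,\quad a_j(z)=N_j\Pr[T_u(z)=1]\,p_j(z).
$$

Thus $a_j(z)$ is the expected number of firing children of a node at level $j-1$, and

$$
p_L(z)=\frac12,\qquad p_{j-1}(z)=\Big(1-\frac{a_j(z)}{N_j}\Big)^{N_j}. \tag{6}
$$

The arities were chosen to keep $a_j(z)$ close to $\mu_j$.

**Claim 5.2.** *For every middle point $z$, we have $|\ln(a_j(z)/\mu_j)|\le1/(2L)$ for $2\le j\le L$, and $|\ln a_1(z)|\le1$.*

*Proof.* Let $\eta=1/(4L^2)$ and $\delta_j=\ln(a_j(z)/\mu_j)$. Since $3k/\sqrt n\le3\eta/4$, inequality (1) and the choice of $N_j$ give

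$$
|\delta_j|\le|\mu_{j+1}+\ln p_j(z)|+3\eta/4+O(2^{-k}).
$$

In particular, $|\delta_L|\le\eta$.

Now let $j<L$ and suppose that $|\delta_{j+1}|\le1/(2L)$. Then $a_{j+1}(z)\le 2L$, so (6) gives $\ln p_j(z)=-a_{j+1}(z)+O(L^22^{-k})$. We have $L^22^{-k}=o(\eta)$, and $|e^t-1|\le|t|+t^2$ for $|t|\le1$. Therefore

$$
|\delta_j|\ \le\ \eta+\mu_{j+1}\big|e^{\delta_{j+1}}-1\big|\ \le\ \eta+\mu_{j+1}\big(|\delta_{j+1}|+\eta\big).
$$

For $2\le j<L$ we have $\mu_{j+1}=1$. Downward induction then gives $|\delta_j|\le2\eta(L-j+1)\le1/(2L)$. Finally, $|\delta_1|\le\eta+L\big(1/(2L)+\eta\big)\le1$. ∎

Next we follow the disagreement between $x$ and $y$ up the tree. For a node $u$ at level $j$, let

$$
\theta_j=\min\big\{\Pr[g_u(x)=1\mid g_u(y)=0],\ \Pr[g_u(y)=1\mid g_u(x)=0]\big\}.
$$

Since $x_s\ne y_s$, we have $\theta_L=1$. Let $\alpha_j=\min\{a_j(x),a_j(y)\}$.

**Claim 5.3.** *For every $j\in[L]$, we have $\ \dfrac1{\theta_{j-1}}\le1+\dfrac1{\alpha_j\theta_j}$.*

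*Proof.* Let $v$ be a node at level $j-1$. A child $u$ fires on $x$ but not on $y$ whenever $T_u(x)=1$, $g_u(x)=0$ and $g_u(y)=1$. This has probability at least $\alpha_j\theta_j/N_j$.

Condition on $g_v(y)=0$, that is, on no child firing on $y$. The children remain independent, and each fires on $x$ with probability at least $\alpha_j\theta_j/N_j$. So

$$
\Pr[g_v(x)=1\mid g_v(y)=0]\ \ge\ 1-e^{-\alpha_j\theta_j}\ \ge\ \frac{\alpha_j\theta_j}{1+\alpha_j\theta_j}.
$$

The same argument applies with $x$ and $y$ exchanged. ∎

We now combine the two claims. For $3\le j\le L$ we have $\alpha_j\ge e^{-1/(2L)}$, and hence

$$
\frac1{\theta_2}\le\sum_{i=0}^{L-2}e^{i/(2L)}\le2L .
$$

Next, $\alpha_2\ge L/2$ gives $1/\theta_1\le5$, and $\alpha_1\ge1/e$ gives $1/\theta_0\le1+5e<15$. Also, $a_1(y)\le e$ and (6) give $p_0(y)\ge(1-e/N_1)^{N_1}\ge1/16$, because $e^e<16$. Thus

$$
\Pr[f(x)=1\text{ and }f(y)=0]\ \ge\ p_0(y)\,\theta_0\ \ge\ \frac1{240}.\qquad∎
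$$

## 6 Conclusion

The adaptive lower bound for monotonicity testing reduces to a tail bound for one fixed set of queries. Theorem 2 and [KMS18] together show that the query complexity is $\tilde\Theta(\sqrt n)$ for every sufficiently small constant $\epsilon$. In this range, adaptivity saves at most a polylogarithmic factor. Up to that factor, this confirms Conjecture 8.1 of [CWX17].

Our bound loses one logarithm in Lemma 4.4. It loses two more by shortening the terms, which keeps the recursion close to critical at every middle point. We do not know whether these losses can be avoided.
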